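\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathfrak A}
\newcommand{\df}{\mathfrak d}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\supp}{{\rm supp}\,}
\newcommand{\Proof}{\noindent{\em Proof.} }
\newcommand{\QED}{\par\hfill$\square$\medskip\par}
\title{On the Global Controllability of the Nonlinear Schr\"odinger Equation\\ in Arbitrarily Short Time by Oscillating Forces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Consider the Schr\"odinger equation with a gauge-invariant polynomial nonlinearity on a compact manifold of dimension two or three. The driving mechanism is a force supported in an open set that meets every geodesic. For defocusing, subcritical nonlinearities it is known that any two states can be joined in a time that depends on their size. We prove that {\em every} positive time suffices. The result holds for either sign and any degree of the nonlinearity and, on surfaces, for all states of finite energy. We use rapidly oscillating forces of zero average, and split the solution into an averaged and a purely oscillatory component. Through the nonlinearity, the latter exerts on the former a ``thrust'' that is not confined to the control region. A contradiction argument then shows that the thrusts span a dense set of forces. Finally, we show by an example that the geometric assumption cannot, in general, be omitted.
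\end{abstract}

\section*{Introduction}
The controllability of the {\em linear} Schr\"odinger equation on a compact manifold is a classical subject. By a theorem of Lebeau \cite{Le}, if the force may act in an open set that meets every geodesic, then any state can be driven to any other in any positive time. For the nonlinear equation, a perturbation argument gives the same conclusion for small states. Large states were treated by Dehman, G\'erard and Lebeau \cite{DGL} on surfaces, and by Laurent on the circle \cite{La1} and on certain three-dimensional manifolds \cite{La3}. The unique continuation hypothesis required in \cite{DGL,La3} has recently been removed by Loyola \cite{Lo}.

These large-data results concern subcritical equations, which in dimensions two and three are also defocusing. They are obtained by damping the solution until it is small, so that the control time depends on the size of the data. They leave open the question of whether this dependence is a property of the equation or only of the method; see the survey \cite{LaS}. To the best of our knowledge, the available short-time results for large data are approximate, and use controls that act on the whole manifold, through Fourier modes \cite{Sa} or through a potential \cite{DN}. The purpose of this article is to answer the question in dimensions two and three.

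Let $M$ be a smooth, compact, connected Riemannian manifold without boundary, of dimension $d\in\{2,3\}$. Let $P$ be a real polynomial of degree $\sigma\ge1$, whose leading coefficient $\kappa\neq0$ may have either sign. We study the problem
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=N(u)+f\ \ \mbox{in }(0,T)\times M\,,\qquad N(u):=P(|u|^2)\,u\,,
\end{equation}
where $f(t,\cdot)$ is supported in an open set $\omega\subset M$ satisfying the geometric control condition
\begin{equation}\label{GCC}
\mbox{every complete geodesic of $M$ meets $\omega$.}
\end{equation}
Our main result, Theorem \ref{T:main}, states that if $s>\frac d2-\frac1{2\sigma}$, then {\em for every $T>0$ and all $u_0,u_1\in H^s(M)$ there is a force that drives $u_0$ exactly to $u_1$ in time $T$}. For $d=2$ this range contains $s=1$, which is the setting of \cite{DGL}. For $d=3$ the theorem includes energy-supercritical equations.

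The idea comes from Galdi's work \cite{Ga} on the self-propulsion of a body in a viscous liquid by time-periodic boundary data. When those data have zero average, the linearized problem produces no net motion. Galdi splits the flow into an averaged and a purely oscillatory component. At leading order the second solves a linear problem, and it acts on the first through the time average of the nonlinear term, which defines a {\em thrust}. He then shows, by contradiction, that absence of motion forces a nonlocal orthogonality condition that a non-zero thrust violates.

We follow the same plan. A time-periodic force in $\omega$ sustains a wave $e^{-i\lambda^2t}w(x)$, where $(\Delta+\lambda^2)w=0$ outside $\omega$. As $\lambda\to\infty$, the averaged component of the solution obeys an equation with a new nonlinearity, modified on the whole of $M$. Since we must steer a function rather than a vector of $\R^3$, we need a dense set of thrusts, and we obtain it by averaging twice. The first averaging produces real potentials $\varphi$ in a certain space $\mathcal V$, built from superpositions of geodesic rays. We do not know whether $\mathcal V$ is all of $L^2$: this is an injectivity question for a geodesic X-ray transform, possibly in the presence of conjugate points. We therefore let these potentials oscillate in resonance with a second wave, which produces the thrust
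\begin{equation}\label{thrust}
\Theta=\mathop{\mbox{weak-lim}}_{n\to\infty}\ \overline{\varphi_n}\,w_n\,.
\end{equation}
A counting argument then shows that no non-zero function is orthogonal to all thrusts (Theorem \ref{T:dense}). Thus the averaged equation can be given, up to a small error, any force on $M$.

Caustics are the main obstacle to this program, because they make high powers of a geometric-optics wave unbounded. We avoid them by using random superpositions of waves, which are bounded in $L^p$, and by estimating the remainder in a Wiener algebra in time, whose norm does not see the factor $e^{-i\lambda^2t}$.

Several further ideas are borrowed. Enlarging the set of available forces by fast oscillations is the method of Agrachev and Sarychev \cite{AS,Sa}. Interacting waves serve as artificial sources in \cite{KLU}, and create a zero mode for the Schr\"odinger equation in \cite{CDS}. The $L^p$ bounds for random waves go back to Paley and Zygmund; see \cite{BL}. That a localized damping has a smoothing effect under \eqref{GCC} was shown in \cite{Al}.

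The paper is organized as follows. Section 1 collects known results and two local controllability properties. Section 2 treats a linear problem with localized damping, and Section 3 justifies the passage to averaged equations. In Section 4 we construct waves of prescribed intensity, and in Section 5 we use them to generate potentials and thrusts. The density of the thrusts is proved in Section 6, and the main theorem in Section 7. Section 8 discusses the assumptions.

\section{Preliminary Results}
Function spaces are taken over $M$. We write $\|\cdot\|_r$ for the $L^r$-norm, $\|\cdot\|_{r_1\to r_2}$ for the operator norm from $L^{r_1}$ to $L^{r_2}$, and $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm on $L^2$. By $\{e_j\}$ we denote an orthonormal basis with $-\Delta e_j=\mu_j^2e_j$, $\mu_j\ge0$, and by $c$ a positive constant that may change from line to line. If $U:L^2\to C(M)$ is bounded, then
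\begin{equation}\label{row}
\sum_j|Ue_j(x)|^2\le\|U\|^2_{2\to\infty}\,,\qquad x\in M\,.
\end{equation}
Multiplying $u$ by $e^{iP(0)t}$, we may assume $P(0)=0$. We fix the exponents
\[
p:=2(2\sigma+1)\ge6\,,\qquad \frac1q:=\frac12+\frac1p\,,\qquad \frac1{q_j}:=\frac1q-\frac jp\quad(0\le j\le2\sigma+1)\,.
\]
All of them lie in $(1,\infty)$.

By \eqref{GCC} and compactness, there are $L>0$ and an open set $\omega_0\Subset\omega$ that meets every geodesic arc of length $L$. We fix $\chi,\chi_1,\chi_2\in C_0^\infty(\omega;[0,1])$ such that $\chi=1$ on $\omega_0$, $\chi_1=1$ near $\supp\chi$, and $\chi_2=1$ near $\supp\chi_1$. We set
\[
M_0:=M\setminus\supp\chi_1\,.
\]
Besides standard facts on pseudodifferential operators and the heat kernel, we shall use the following four results.

\smallskip
(a) The energy of solutions to $\partial_t^2y-\Delta y+\chi^2\partial_ty=0$ decays at a uniform exponential rate \cite{RT,BLR}. If $y(0)=0$ and $\partial_ty(0)=g$, then $\int_0^\infty e^{i\lambda t}\partial_ty\dd t=-i\lambda R(\lambda)g$, where
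\[
R(\lambda):=(-\Delta-\lambda^2-i\lambda\chi^2)^{-1}.
\]
Hence $\lambda R(\lambda)$ extends holomorphically to a neighborhood of $\{{\rm Im}\,\lambda\ge0\}$, and
\begin{equation}\label{res}
\|\lambda R(\lambda)\|_{2\to2}\le c\,,\qquad {\rm Im}\,\lambda\ge0\,.
\end{equation}

(b) The spectral projector $\Pi_j$ of $\sqrt{-\Delta}$ on $[j,j+1)$ satisfies \cite{So}
\begin{equation}\label{sogge}
\|\Pi_j\|_{2\to\infty}\le c\,(1+j)^{\frac{d-1}2}\,,\qquad \|\Pi_j\|_{2\to p}\le c\,(1+j)^{\frac{d-1}2-\frac dp}\le c\,(1+j)^{1-\frac3p}\,.
\end{equation}

(c) For every $T>0$ and $g\in L^2$ one has $\|g\|_2^2\le c(T)\int_0^T\|\chi e^{it\Delta}g\|_2^2\dd t$ \cite{Le}.

\smallskip
(d) Let $s>\frac d2-\frac1{2\sigma}$. Choose $\ell>2\sigma$ with $s>\frac d2-\frac1\ell$, and put
\[
X_T:=C([0,T];H^s)\cap L^\ell(0,T;L^\infty)\,.
\]
By the Strichartz estimates of \cite{BGT} and the product rule in $H^s\cap L^\infty$, for $T\le1$,
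\begin{equation}\label{lwp}
\begin{aligned}
\|u\|_{X_T}&\le c\,\big(\|u(0)\|_{H^s}+\|i\partial_tu+\Delta u\|_{L^1(0,T;H^s)}\big)\,,\\
\|N(u)-N(v)\|_{L^1(0,T;H^s)}&\le c\,T^{1-\frac{2\sigma}\ell}(\varrho^2+\varrho^{2\sigma})\|u-v\|_{X_T}\quad\mbox{if }\|u\|_{X_T},\|v\|_{X_T}\le\varrho\,.
\end{aligned}
\end{equation}
In particular, solutions to \eqref{NLS} are unique in $X_T$.

\smallskip
The next lemma reduces our problem to that of driving a smooth state close to zero. Its proof combines familiar arguments; cf.\ \cite{BZ,DGL}.

\begin{lemma}\label{L:local}
Let $s$ be as in {\rm(d)}, and consider forces in $L^\infty(0,T;H^s)$ supported in $\supp\chi$ and solutions in $X_T$.
\begin{itemize}
\item[{\rm(i)}] Given $T\in(0,1]$, every sufficiently small $u_0\in H^s$ can be driven to $0$ in time $T$.
\item[{\rm(ii)}] Every $u_0\in H^s$ can be driven to some smooth state in any sufficiently small time $T$.
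\end{itemize}
\end{lemma}
\Proof Let $\Pi$ be the spectral projector of $-\Delta$ on $[\Lambda,\infty)$, $\Lambda\ge0$, and set
\[
\Gamma:=\frac1T\int_0^T\Pi\,e^{-it\Delta}\chi^2e^{it\Delta}\,\Pi\dd t\,,\qquad D_s:=(1-\Delta)^{s/2}.
\]
Since $D_s\chi^2D_s^{-1}-\chi^2$ has order $-1$, the operator $D_s\Gamma D_s^{-1}-\Gamma$ is compact on $\Pi L^2$, with norm at most $c\,(1+\Lambda)^{-1/2}$. If $\Lambda=0$, then $\Gamma$ is invertible on $L^2$ by (c). It is therefore injective and Fredholm of index zero on $H^s$, hence invertible there.

We claim that, for $\Lambda=\Lambda(T)$ large, $\Gamma^{-1}$ is bounded on $\Pi H^s$ {\em uniformly in} $T$. Let $g=\Pi g$ and $y=\rho(t/T)e^{it\Delta}g$, with a fixed $\rho\in C_0^\infty(0,1)$, $\rho\not\equiv0$. Put $\hat y(\tau)=\int e^{i\tau t}y\dd t$. Then
\[
\|\hat y(\tau)\|_2\le c\,\Lambda^{-\frac12}\|(\tau+\Delta)\hat y(\tau)\|_2+c\,\|\chi\hat y(\tau)\|_2\,.
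\]
For $\tau\ge\Lambda/2$ this follows from \eqref{res}, and for $\tau<\Lambda/2$ from the spectral theorem. Plancherel's identity gives
\[
T\|g\|_2^2\le\frac c{\Lambda T}\|g\|_2^2+c\,T\,(\Gamma g,g)\,.
\]
For $\Lambda T^2$ large, $\Gamma$ is thus bounded below on $\Pi L^2$ independently of $T$, and the claim follows.

In either case, given $v\in X_T$, let $u$ solve $i\partial_tu+\Delta u=N(v)+f$, $u(0)=u_0$, with
\[
f:=-\frac1T\,\chi^2e^{it\Delta}\,\Gamma^{-1}\Pi\Big(iu_0+\int_0^Te^{-it'\Delta}N(v)\dd t'\Big)\,.
\]
Then $\Pi u(T)=0$. By \eqref{lwp}, the map $v\mapsto u$ is a contraction of a ball of $X_T$ with radius proportional to $\|u_0\|_{H^s}$, provided either $\Lambda=0$ and $u_0$ is small, or $\Lambda=\Lambda(T)$ and $T$ is small. Its fixed point proves (i) and (ii), respectively.\QED

\section{On the Resolution of a Linear Problem with Localized Damping}
We begin with $L^p$-estimates for the stationary problem.

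\begin{lemma}\label{L:res}
Let ${\rm Im}\,\lambda\ge0$ and $|\lambda|\ge1$. Then
\begin{equation}\label{quasi}
\|w\|_\infty\le c\,|\lambda|^{\frac{d-1}2}\big(\|w\|_2+|\lambda|^{-1}\|(\Delta+\lambda^2)w\|_2\big)\,,\qquad w\in H^2.
\end{equation}
Moreover, $R(\lambda):L^q\to L^p$ is compact, and
\begin{equation}\label{qp}
\|R(\lambda)\|_{q\to p}\le c\,|\lambda|^{-1/p}.
\end{equation}
\end{lemma}
\Proof Set $k=|\lambda|$, $Q=1+k^{-1}|\Delta+k^2|$ and $\theta=1-\frac2p>\frac12$. Since $|\mu^2-k^2|\le|\mu^2-\lambda^2|$ for real $\mu$,
\begin{equation}\label{Q}
\|Qw\|_2\le\|w\|_2+k^{-1}\|(\Delta+\lambda^2)w\|_2\,.
\end{equation}
On the range of $\Pi_j$ we have $Q\ge c\,(1+|j-k|)$, and also $Q\ge c\,j^2/k$ if $j\ge2k$. Hence \eqref{sogge} and the Cauchy--Schwarz inequality give
\begin{align*}
\|Q^{-1}\|^2_{2\to\infty}&\le c\,k^{d-1}+c\,k^2\sum_{j\ge2k}j^{d-5}\le c\,k^{d-1},\\
\|Q^{-\theta}\|^2_{2\to p}&\le c\,k^{2-\frac6p}+c\,k^{2\theta}\sum_{j\ge2k}j^{-2+\frac2p}\le c\,k^{2-\frac6p}.
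\end{align*}
The first bound and \eqref{Q} prove \eqref{quasi}. By complex interpolation and duality, the first bound also yields $\|Q^{\theta-1}\|_{q\to2}\le c\,k^{2/p}$.

Next, \eqref{res} and \eqref{Q} give $\|QR(\lambda)\|_{2\to2}\le c/k$. The same is true of $R(\lambda)Q$, because $R(\lambda)^*=R(-\overline\lambda)$, and hence, by interpolation, of $Q^\theta R(\lambda)Q^{1-\theta}$. Therefore
\[
\|R(\lambda)\|_{q\to p}\le c\,k^{1-\frac3p}\,k^{-1}\,k^{\frac2p}\,,
\]
which is \eqref{qp}. Finally, $R(\lambda)$ maps $L^q$ into $W^{2,q}$, which embeds compactly in $L^p$.\QED

For real $\lambda$ we introduce the space of waves and the operator that generates them:
\[
\mathcal H_\lambda:=\{w\in L^p:\ (\Delta+\lambda^2)w=0\ \mbox{ in }M_0\}\,,\qquad S_\lambda:=\lambda R(\lambda)\chi\,.
\]
We have
\begin{equation}\label{S}
(\Delta+\lambda^2)S_\lambda=-\lambda\chi-i\lambda\chi^2S_\lambda\,,\qquad \|S_\lambda\|_{2\to\infty}\le c\,(1+|\lambda|)^{\frac{d-1}2}.
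\end{equation}
The bound follows from \eqref{res} and \eqref{quasi}, or from $H^2\subset L^\infty$ when $|\lambda|\le1$. In particular, $S_\lambda$ maps $L^2$ into $\mathcal H_\lambda$. On average over $\lambda$, these waves reproduce the heat kernel.

\begin{lemma}\label{L:mean}
For $k\ge1$,
\begin{equation}\label{mean}
\int_\R e^{-\lambda^2/k^2}S_\lambda S_\lambda^*\dd\lambda=\pi\,e^{\Delta/k^2}+(k^2-\Delta)^{-1}B_k\,(k^2-\Delta)^{-1},
\end{equation}
where $\|B_k\|_{2\to2}\le c\,k^3$ and $\|(k^2-\Delta)^{-1}\|^2_{2\to\infty}\le c\,k^{d-4}$.
\end{lemma}
\Proof For real $\lambda$, the resolvent identity shows that $S_\lambda S_\lambda^*$ is the imaginary part of the operator $\lambda R(\lambda)$. In $\int e^{-\lambda^2/k^2}\lambda R(\lambda)\dd\lambda$ we move the contour to ${\rm Im}\,\lambda=k$. There, with $R_0=(-\Delta-\lambda^2)^{-1}$,
\[
R=R_0+R_0\,(i\lambda\chi^2-\lambda^2\chi^2R\chi^2)\,R_0\,.
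\]
For real $\mu$, the residue theorem and the oddness of the integrand give
\[
\int_{{\rm Im}\,\lambda=k}\frac{\lambda\,e^{-\lambda^2/k^2}}{\mu^2-\lambda^2}\dd\lambda=i\pi\,e^{-\mu^2/k^2},
\]
so that $R_0$ contributes the first term in \eqref{mean}. On the contour, $|\mu\pm\lambda|\ge(|\mu|+k)k/(3|\lambda|)$, whence $\|(k^2-\Delta)R_0\|_{2\to2}\le c\,|\lambda|^2/k^2$. By \eqref{res}, the remaining contribution has the stated form, with
\[
\|B_k\|_{2\to2}\le c\int_{{\rm Im}\,\lambda=k}e^{-({\rm Re}\,\lambda)^2/k^2}\,|\lambda|^6k^{-4}\,|{\rm d}\lambda|\le c\,k^3.
\]
The last assertion follows from \eqref{sogge}.\QED

We now pass to the evolution problem. Let $Y$ be a Banach space, let $m,\gamma\ge0$, and write $\hat u(z)=\int e^{izt}u(t)\dd t$. We denote by $\W^m_\gamma(Y)$ the space of functions $u:\R\to Y$ such that $e^{-\gamma t}u$ is the inverse Fourier transform of an integrable function, and
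\[
\|u\|_{\W^m_\gamma(Y)}:=\int_\R(1+|\tau|)^m\|\hat u(\tau+i\gamma)\|_Y\dd\tau<\infty\,.
\]
This space embeds in $C^{[m]}(\R;Y)$. Complex conjugation preserves its norm, and multiplication by $e^{i\Omega t}$, $\Omega\in\R$, preserves the norm of $\W^0_\gamma$. If $\frac1r=\frac1{r_1}+\frac1{r_2}$, then
\begin{equation}\label{prod}
\|uv\|_{\W^m_\gamma(L^r)}\le\|u\|_{\W^m_0(L^{r_1})}\|v\|_{\W^m_\gamma(L^{r_2})}\,.
\end{equation}
For $\gamma\ge1$ we define the operator $K$ by
\[
\widehat{KF}(z):=-R(\sqrt z\,)\,\hat F(z)\,,\qquad{\rm Im}\,z=\gamma\,,
\]
with $\sqrt z$ in the first quadrant.

\begin{lemma}\label{L:K}
Let $\varepsilon=1/(2p)$, and let $F\in\W^m_\gamma(L^q)$ have compact support in $[0,\infty)$. Then $r:=KF$ vanishes for $t\le0$, solves $i\partial_tr+\Delta r=F$ in $\R\times M_0$, and satisfies
\begin{equation}\label{K1}
\gamma^{\varepsilon}\|r\|_{\W^m_\gamma(L^p)}+\|r\|_{\W^{m+\varepsilon}_\gamma(L^p)}\le c\,\|F\|_{\W^m_\gamma(L^q)}\,,
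\end{equation}
with $c$ independent of $\gamma$. Moreover, if $\vartheta,\vartheta_1\in C_0^\infty(\R)$ and $\vartheta_1=1$ near $\supp\vartheta$, then
\begin{equation}\label{K2}
\|\vartheta r\|_{\W^{m+\varepsilon}_\gamma(L^p)}\le c\,\big(\|\vartheta F\|_{\W^m_\gamma(L^q)}+\|\vartheta_1r\|_{\W^m_\gamma(L^p)}+\|r\|_{\W^0_\gamma(L^p)}\big)\,,
\end{equation}
with $c=c(m,\gamma,\vartheta,\vartheta_1)$.
\end{lemma}
\Proof Estimate \eqref{K1} is a consequence of \eqref{qp}. Since $R(\sqrt z\,)$ is holomorphic and bounded for ${\rm Im}\,z\ge1$, the Paley--Wiener theorem gives $r=0$ for $t\le0$. If $Z$ denotes the multiplier $\sqrt z$, then
\[
i\partial_tr+\Delta r+i\chi^2Zr=F\,,
\]
which proves the equation in $\R\times M_0$. It also follows that
\[
\vartheta r=K\big(\vartheta F+i\vartheta'r+i\chi^2[Z,\vartheta]\,\vartheta_1r-i\chi^2\vartheta Z(1-\vartheta_1)r\big)\,.
\]
The commutator $[Z,\vartheta]$ is bounded on $\W^m_\gamma$, because $|\sqrt{\tau+i\gamma}-\sqrt{\tau'+i\gamma}\,|\le|\tau-\tau'|$. Furthermore, $\sqrt{\tau+i\gamma}$ is a symbol of order $\frac12$, so its kernel is smooth and rapidly decreasing away from the origin. Hence $\vartheta Z(1-\vartheta_1)$ maps $\W^0_\gamma$ into $\W^m_\gamma$, and \eqref{K2} follows from \eqref{K1}.\QED

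\section{On the Passage to Averaged Equations}
From here to the proof of Theorem \ref{T:app} we fix $T>0$, $u_0\in C^\infty(M)$ and an integer $m_0\ge1$, and we put $J=(0,T/2)$. Since averaging changes the nonlinearity, we consider all polynomials of the form
\begin{equation}\label{G}
G(v)=N(v)+\sum_{a+b\le2\sigma+1}g_{ab}(t,x)\,v^a\overline v^{\,b}\,,\qquad g_{ab}\in C_0^\infty(J;L^{q_{a+b}})\,.
\end{equation}

\begin{definition}\label{D:def}{\rm
A {\em trajectory} of $G$ is a function $u\in C^\infty([0,T];L^p)$ such that $u(0)=u_0$ and $i\partial_tu+\Delta u=G(u)$ in the sense of distributions in $(0,T)\times M_0$. The {\em defect} of $G$ is
\[
\df(G):=\inf\Big\{\sum_{j=0}^{m_0}\|\partial_t^ju(T)\|_p:\ u\mbox{ is a trajectory of }G\Big\}\in[0,\infty]\,.
\]
We denote by $\A$ the set of all $G$ with $\df(G)\ge\df(N)$.}
\end{definition}

Clearly $N\in\A$. We shall prove that $\df(N)=0$ by exhibiting an element of $\A$ with zero defect.

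Two substitutions leave the defect unchanged. First, let $\alpha\in C_0^\infty(J)$, $w\in\mathcal H_\lambda$ and $W=\alpha(t)e^{-i\lambda^2t}w$. Then $v+W$ is a trajectory of $G$ if and only if $v$ is a trajectory of
\begin{equation}\label{shift}
G^W(v):=G(v+W)-i\alpha'(t)e^{-i\lambda^2t}w\,.
\end{equation}
This is the splitting into averaged and oscillatory components. By H\"older's inequality, $G^W$ is of the form \eqref{G}, and $\df(G^W)=\df(G)$. Second, if $\beta\in C_0^\infty(J;\R)$, multiplication of trajectories by $\exp(i\int_0^t\beta)$ shows that, for $V\in C_0^\infty(J;L^2)$,
\begin{equation}\label{gauge}
\df\big(N+Vv\big)=\df\big(N+(V-\beta)v\big)\,.
\end{equation}

We write $G_n\to G$ if $G_n-G$ is the sum of a fixed number of terms $h_n(t,x)v^a\overline v^{\,b}$, each of one of the following types, where $\alpha\in C_0^\infty(J)$:
\begin{itemize}
\item[(I)] $h_n\to0$ in $\W^0_0(L^{q_{a+b}})$;
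\item[(II)] $h_n=\alpha(t)g_n(x)$, with $g_n\to0$ weakly in $L^{q_{a+b}}$;
\item[(III)] $h_n=\alpha(t)e^{-i\Omega_nt}g_n(x)$, with $g_n$ bounded in $L^{q_{a+b}}$, $\Omega_n\in\R$ and $|\Omega_n|\to\infty$.
\end{itemize}

\begin{lemma}\label{L:av}
If $G_n\to G$, then $\limsup\df(G_n)\le\df(G)$. In particular, if all $G_n$ belong to $\A$, so does $G$.
\end{lemma}
\Proof Let $u$ be a trajectory of $G$, extended to an element of $C_0^\infty(\R;L^p)$. Choose $\zeta\in C_0^\infty(\R)$ equal to $1$ on $[0,T]$, and set $F_n=G_n(u)-G(u)$. We look for $r_n$, vanishing for $t\le0$, such that
\begin{equation}\label{fix}
r_n=K\big[\zeta\,\big(G_n(u+r_n)-G_n(u)\big)\big]+KF_n\,.
\end{equation}

We first show that $KF_n\to0$ in $\W^0_\gamma(L^p)$ for each fixed $\gamma\ge1$. For terms of type (I) this follows from \eqref{prod} and \eqref{K1}. For the other two types, let $y=\alpha u^a\overline u^{\,b}$, and put $\Omega_n=0$ in case (II). The norm to be estimated is
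\[
\int_\R\big\|R\big(\sqrt{\tau+\Omega_n+i\gamma}\,\big)\,g_n\,\hat y(\tau+i\gamma)\big\|_p\dd\tau\,.
\]
The integrand has an integrable majorant independent of $n$. It tends to zero for each $\tau$, by the compactness of $R$ in case (II) and by \eqref{qp} in case (III).

Next, write
\[
\zeta\,\big(G_n(u+r)-G_n(u)\big)=\sum_{a+b\ge1}h^n_{ab}\,r^a\overline r^{\,b}.
\]
The coefficients $h^n_{ab}$ are supported in $\supp\zeta$ and are bounded in $\W^0_0(L^{q_{a+b}})$, uniformly in $n$. By \eqref{prod} and \eqref{K1}, we can fix $\gamma$, independent of $n$, so that the terms with $a+b=1$ contribute to \eqref{fix} an operator of norm at most $\frac12$ on $\W^0_\gamma(L^p)$. For $a+b\ge2$ we have
\[
e^{-\gamma t}h^n_{ab}\,r^a\overline r^{\,b}=\big(e^{(a+b-1)\gamma t}h^n_{ab}\big)(e^{-\gamma t}r)^a(e^{-\gamma t}\overline r)^b,
\]
so these terms have Lipschitz constant at most $c(\gamma)\delta$ on a ball of radius $\delta\le1$. For large $n$, the contraction principle thus provides a solution to \eqref{fix}, and $r_n\to0$ in $\W^0_\gamma(L^p)$.

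For fixed $n$ the coefficients are smooth in $t$. Repeated use of \eqref{prod} and \eqref{K1} gives $r_n\in\W^m_\gamma(L^p)$ for all $m$. Hence $u+r_n$ is a trajectory of $G_n$.

Finally, for $t>T/2$ the source in \eqref{fix} reduces to $\zeta\,(N(u+r_n)-N(u))$. Suppose that $\vartheta r_n\to0$ in $\W^m_\gamma(L^p)$ for all $\vartheta\in C_0^\infty(T/2,\infty)$, as is the case for $m=0$. Then \eqref{prod} and \eqref{K2} give the same property with $m+\varepsilon$ in place of $m$. It therefore holds for all $m$, and $\partial_t^jr_n(T)\to0$ in $L^p$ for every $j$. Since $u$ was arbitrary, the lemma follows.\QED

\section{On the Intensity of Time-Periodic Waves}
By a {\em wave sequence} we mean a sequence $w_n\in\mathcal H_{\lambda_n}$, bounded in $L^p$, with $|\lambda_n|\to\infty$. A weak limit of $|w_n|^2$ in $L^{p/2}$ is called an {\em intensity}. We denote by $\mathcal C$ the closed convex cone of $L^{p/2}(M;\R)$ generated by the intensities.

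The next lemma allows us to work with operators instead of individual waves.

\begin{lemma}\label{L:rand}
Let $\mathcal B$ be a continuous Hermitian quadratic form on $L^p$ such that $\liminf\mathcal B(w_n)\ge0$ for every wave sequence. For $|\lambda|\ge1$, let $U_\lambda:L^2\to\mathcal H_\lambda\cap C(M)$ satisfy $\|U_\lambda\|_{2\to\infty}\le c\,|\lambda|^{(d-1)/2}$. Then there is a bounded function $\eta$, vanishing as $|\lambda|\to\infty$, such that
\[
\sum_{j\le n}\mathcal B(U_\lambda e_j)\ge-\eta(\lambda)\,|\lambda|^{d-1}\qquad\mbox{for all }n\,.
\]
\end{lemma}
\Proof By homogeneity, the assumption means that $\mathcal B(w)\ge-\eta_0(\lambda)\|w\|_p^2$ on $\mathcal H_\lambda$, where $\eta_0\ge0$ is bounded and vanishes at infinity. Apply this to $w=\sum_{j\le n}\pm\,U_\lambda e_j$, with independent random signs. The expectation of $\mathcal B(w)$ is the sum in the statement. By Khinchine's inequality and \eqref{row}, the expectation of $\|w\|_p^2$ is at most $c\,|\lambda|^{d-1}$.\QED

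Let $S^*M$ be the unit cosphere bundle with its Liouville measure, $\Phi_t$ the geodesic flow, and $\mathsf X$ its generator. We write $x_t(\xi)$ for the base point of $\Phi_t\xi$, and $\langle F\rangle(x)$ for the integral of $F$ over the fiber $S_x^*M$. A smooth real function $F$ on $S^*M$ will be called {\em admissible} if $\mathsf XF=0$ over $M\setminus\supp\chi$. We set
\[
\mathcal V_0:=\{\langle F\rangle:\ F\mbox{ admissible}\}\,,
\]
and denote by $\mathcal V$ the closure of $\mathcal V_0+i\mathcal V_0$ in $L^2$.

\begin{lemma}\label{L:cone}
If $\varphi\in\mathcal V_0$, then $\varphi+c_0\in\mathcal C$ for all sufficiently large constants $c_0$. In particular, $1\in\mathcal C$.
\end{lemma}
\Proof If $F$ is admissible, so is $(F+c)^{1/2}$ for large $c$. It is therefore enough to show that $\langle a^2\rangle\in\mathcal C$ for every admissible $a$.

Let $A$ be a classical pseudodifferential operator of order $0$ with principal symbol $a$. We take its kernel supported so close to the diagonal that $(1-\chi_1)A\chi=0$. Since $a$ is admissible, the principal symbol of $(1-\chi_1)[\Delta,A]$ vanishes, and this operator is bounded on $L^2$. For $|\lambda|\ge1$ put
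\[
U_\lambda:=AS_\lambda+R(\lambda)(1-\chi_1)[\Delta,A]S_\lambda\,.
\]
By \eqref{S}, $(\Delta+\lambda^2)U_\lambda g=0$ in $M_0$ for all $g\in L^2$. From \eqref{res} and \eqref{S} we get $\|S_\lambda g\|_{H^1}\le c\,|\lambda|\,\|g\|_2$, and hence $\|(\Delta+\lambda^2)AS_\lambda\|_{2\to2}\le c\,|\lambda|$. Thus \eqref{quasi} and \eqref{res} yield
\begin{equation}\label{U}
\|AS_\lambda\|_{2\to\infty}\le c\,|\lambda|^{\frac{d-1}2}\,,\qquad\|U_\lambda-AS_\lambda\|_{2\to\infty}\le c\,|\lambda|^{\frac{d-3}2}.
\end{equation}
By \eqref{row}, the functions
\[
\rho_k(x):=k^{-d}\int_{|\lambda|\ge1}e^{-\lambda^2/k^2}\sum_j|U_\lambda e_j(x)|^2\dd\lambda
\]
are uniformly bounded. The last term of \eqref{mean} has trace norm $O(k^{d-1})$. Therefore, for smooth $\nu$, \eqref{U} and Lemma \ref{L:mean} give
\[
\int_M\nu\rho_k=\pi k^{-d}\,{\rm tr}\,\big(A^*\nu A\,e^{\Delta/k^2}\big)+O(k^{-1})\,.
\]
By the local Weyl law, the right-hand side tends to $c_d\int_M\nu\,\langle a^2\rangle$, with $c_d>0$. So $\rho_k\to c_d\langle a^2\rangle$ weakly-$*$ in $L^\infty$.

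Now let $\nu$ be an element of the dual of $L^{p/2}(M;\R)$ that is non-negative on $\mathcal C$. By weak compactness, the form $\mathcal B(w)=\int\nu|w|^2$ satisfies the assumption of Lemma \ref{L:rand}. Hence $\liminf\int\nu\rho_k\ge0$, that is, $\int\nu\,\langle a^2\rangle\ge0$. The Hahn--Banach theorem concludes the proof.\QED

\section{On the Generation of Potentials and Thrusts}
The first averaging produces potentials.

\begin{lemma}\label{L:pot}
Let $V=\sum_l\beta_l(t)\varphi_l(x)$ be a finite sum, with real $\beta_l\in C_0^\infty(J)$ and real $\varphi_l\in\mathcal V$. Then $N+Vv\in\A$.
\end{lemma}
\Proof Let $D=\partial_v\partial_{\overline v}$, which lowers the degree of a polynomial by two. All coefficients in this proof are finite sums of products of a function of $t$ and a function of $x$. Each passage to the limit is an application of Lemma \ref{L:av}.

\smallskip
{\em Step 1.} Let $G\in\A$ have such coefficients, let $\alpha\in C_0^\infty(J;\R)$, and let $I$ be the intensity of a wave sequence $\{w_n\}$. Along a subsequence, $|w_n|^{2j}\to I_j$ weakly in $L^{p/2j}$ for $1\le j\le\sigma$, with $I_1=I$. Put $W_n=\alpha e^{-i\lambda_n^2t}w_n$, and expand \eqref{shift} by Taylor's formula. The terms with unequal powers of $W_n$ and $\overline{W_n}$ are of type (III), as is the term containing $\alpha'$. The others converge in the sense of (II). Hence
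\[
\Big(1+\sum_{j=1}^\sigma\frac{\alpha^{2j}I_j}{(j!)^2}\,D^j\Big)G\in\A\,.
\]
We apply this operation $n$ times, with $\alpha/\sqrt n$ in place of $\alpha$. The result is a combination of the finitely many terms $\alpha^{2j}I_{j_1}\cdots I_{j_r}D^jG$, $j=j_1+\dots+j_r\le\sigma$. Its numerical coefficients converge as $n\to\infty$, and the limit is $\exp(\alpha^2ID)G$. Repeating the argument with other intensities and taking limits in $L^{p/2}$, we find that $\exp(HD)N\in\A$ for every finite sum
\begin{equation}\label{H}
H=\sum_l\alpha_l(t)^2\,I^{(l)}(x)\,,\qquad\alpha_l\in C_0^\infty(J;\R)\,,\quad I^{(l)}\in\mathcal C\,.
\end{equation}

{\em Step 2.} Replace each $\alpha_l(t)$ by $\alpha_l(t)\phi(nt)$, where $\phi$ is a real trigonometric polynomial, and let $n\to\infty$. Denoting by $[\,\cdot\,]$ the average over a period, we get
\[
\sum_{j=0}^\sigma\frac{[\phi^{2j}]}{j!}\,H^jD^jN\in\A\,.
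\]
Let $\phi$ run through the Dirichlet kernels, normalized by $[\phi^{2\sigma}]=1$. Then $[\phi^{2j}]\to0$ for $0<j<\sigma$. Since $D^\sigma N=\sigma!\,\kappa_1v$ with $\kappa_1:=(\sigma+1)!\,\kappa$, it follows that
\begin{equation}\label{Hs}
N+\kappa_1H^\sigma v\in\A\,.
\end{equation}

{\em Step 3.} Since $q_1=2$, we may assume by density that $\varphi_l\in\mathcal V_0$. Let $\zeta\in C_0^\infty(J;\R)$ equal $1$ on the supports of the $\beta_l$. For $h\ge1$ set
\[
H:=h\,\zeta^2+\sum_l\tilde\beta_l\varphi_l\,,\qquad\tilde\beta_l:=\frac{h^{1-\sigma}}{\sigma\kappa_1}\,\beta_l\,.
\]
By Lemma \ref{L:cone} there is $c_0$, independent of $h$, with $|\tilde\beta_l|<c_0$ and $c_0\pm\varphi_l\in\mathcal C$. The identity
\[
H=\zeta^2\sum_l\Big((c_0+\tilde\beta_l)(c_0+\varphi_l)+c_0(c_0-\varphi_l)\Big)+\zeta^2\Big(h-c_0\sum_l(2c_0+\tilde\beta_l)\Big)
\]
shows that $H$ has the form \eqref{H} for large $h$. Moreover,
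\[
\kappa_1H^\sigma=\kappa_1h^\sigma\zeta^{2\sigma}+V+O(h^{-\sigma})\qquad\mbox{in }\W_0^0(L^2)\,.
\]
We insert this in \eqref{Hs}, remove the first term by \eqref{gauge}, and let $h\to\infty$.\QED

The second averaging produces additive forces.

\begin{definition}{\rm
A function $\Theta\in L^q$ is a {\em thrust} if \eqref{thrust} holds in $L^q$ for some wave sequence $\{w_n\}$ and some sequence $\{\varphi_n\}\subset\mathcal V$ bounded in $L^2$.}
\end{definition}
Notice that complex multiples of a thrust are again thrusts.

\begin{lemma}\label{L:thrust}
If $\Theta_1,\dots,\Theta_r$ are thrusts and $\alpha_1,\dots,\alpha_r\in C_0^\infty(J;\R)$, then $N+\sum_l\alpha_l\Theta_l\in\A$.
\end{lemma}
\Proof Let $w_{l,n}\in\mathcal H_{\lambda_{l,n}}$ and $\varphi_{l,n}$ generate $\Theta_l$, and set $E_{l,n}=\lambda_{l,n}^2$. Passing to subsequences, we may assume $E_{l+1,n}\ge nE_{l,n}$. Then every fixed non-trivial integer combination of $E_{1,n},\dots,E_{r,n}$ tends to infinity in modulus. Let $\zeta\in C_0^\infty(J;\R)$ equal $1$ on the supports of the $\alpha_l$. For $\delta>0$ put
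\[
V_n:=\frac2\delta\sum_l\alpha_l\,{\rm Re}\,\big(e^{-iE_{l,n}t}\varphi_{l,n}\big)\,,\qquad W_n:=\delta\,\zeta\sum_le^{-iE_{l,n}t}w_{l,n}\,.
\]
By Lemma \ref{L:pot} and \eqref{shift},
\[
N(v+W_n)+V_n\,(v+W_n)-i\delta\zeta'\sum_le^{-iE_{l,n}t}w_{l,n}\ \in\ \A\,.
\]
Every term here is of type (III), except for $N(v)$, the sum $\sum_l\alpha_l\overline{\varphi_{l,n}}\,w_{l,n}$, and the non-oscillating part of $N(v+W_n)-N(v)$. The last is at least quadratic in $W_n$, and its coefficients converge weakly along a subsequence independent of $\delta$. By Lemma \ref{L:av},
\[
N+\sum_l\alpha_l\Theta_l+\sum_{j=1}^\sigma\delta^{2j}N_j\in\A\,,
\]
where the polynomials $N_j$ do not depend on $\delta$ and have coefficients as in \eqref{G}. We conclude by letting $\delta\to0$.\QED

\section{On the Density of the Thrusts}
Let $\mathcal P$ be the orthogonal projector of $L^2$ onto $\mathcal V$, and let $b_y(x)$ be the kernel of $e^{\Delta/2k^2}$. We recall that, for large $k$,
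\begin{equation}\label{heat}
0\le b_y\le c\,k^d\ \mbox{ on }M\,,\qquad b_y(x)\ge c^{-1}k^d\ \mbox{ if }{\rm dist}(x,y)\le1/k\,.
\end{equation}
The only information we need on the size of $\mathcal V$ is the following.

\begin{lemma}\label{L:X}
For all large $k$ and all $y\in M$, we have $\|\mathcal Pb_y\|^2_{H^{-1/2}}\ge c\,k^{d-1}$.
\end{lemma}
\Proof By the choice of $\chi$, the quantity $\theta(\xi,t)=\int_0^t\chi^2(x_{t'}(\xi))\dd t'$ tends to $\infty$ with $t$, uniformly in $\xi\in S^*M$. Fix $t_0$ with $\theta(\cdot,t_0)\ge1$, and a non-negative $\beta\in C_0^\infty(0,\infty)$ equal to $1$ on $[1,t_0+1]$. The weight $\varpi=\beta\circ\theta$ is smooth and non-negative, has compact support in $t$, and equals $1$ for $t\in[t_0,t_0+1]$. Define $\mathcal I:L^2(M)\to L^2(S^*M)$ by
\[
\mathcal Ig(\xi):=\int_\R\varpi(\xi,t)\,g(x_t(\xi))\dd t\,.
\]
The lemma follows from the three properties
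\begin{equation}\label{three}
\mathcal I=\mathcal I\mathcal P\,,\qquad\|\mathcal Ig\|_2\le c\,\|g\|_{H^{-1/2}}\,,\qquad\|\mathcal Ib_y\|_2^2\ge c\,k^{d-1}.
\end{equation}

To prove the first, let $h$ be a smooth real function on $S^*M$. By the invariance of the Liouville measure, $\mathcal I^*h=\langle F\rangle$, where
\[
F(\xi)=\int_\R\varpi(\Phi_{-t}\xi,t)\,h(\Phi_{-t}\xi)\dd t\,,\qquad \mathsf XF(\xi)=\int_\R(\partial_t\varpi)(\Phi_{-t}\xi,t)\,h(\Phi_{-t}\xi)\dd t\,.
\]
The last integrand contains the factor $\chi^2(x_0(\xi))$, so $F$ is admissible. Hence the range of $\mathcal I^*$ lies in $\mathcal V$.

For the second, use a partition of unity in $t$ to write $\mathcal I$ as a finite sum of operators $\mathcal I_l$ whose weights are supported in intervals shorter than the injectivity radius. Then
\[
\mathcal I_l^*\mathcal I_l\,g(x)=\int_{S_x^*M}\int_\R\varpi_l(\xi,t)\,g(x_t(\xi))\dd t\dd\xi\,,
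\]
where $\varpi_l$ is smooth and supported where $|t|$ is less than that radius. An operator of this form is pseudodifferential of order $-1$; see \cite[Section 4]{FSU}. Thus $\|\mathcal I_lg\|_2^2=(\mathcal I_l^*\mathcal I_lg,g)\le c\,\|g\|^2_{H^{-1/2}}$.

For the third, we use $b_y\ge0$, the invariance of the measure and \eqref{heat}:
\begin{align*}
\|\mathcal Ib_y\|_2^2&\ge\int_{S^*M}\Big(\int_0^1b_y(x_t(\xi))\dd t\Big)^2{\rm d}\xi\\
&\ge\frac12\int_0^{1/(2k)}\!\!\int_{S^*M}b_y(x_0(\xi))\,b_y(x_t(\xi))\dd\xi\dd t\ge c\,k^{-1}k^{-d}k^{2d}.
\end{align*}
This proves \eqref{three}.\QED

We can now carry out the contradiction argument.

\begin{theorem}\label{T:dense}
The linear span of the thrusts is dense in $L^q$.
\end{theorem}
\Proof Suppose not. Then there is $\psi\neq0$ in $L^{q'}$, $\frac1{q'}=\frac12-\frac1p$, such that $\int_M\psi\,\Theta=0$ for every thrust $\Theta$. Given a wave sequence $\{w_n\}$, the functions $\varphi_n=\mathcal P(\psi w_n)$ are bounded in $L^2$, and $\int_M\psi\,\overline{\varphi_n}\,w_n=\|\mathcal P(\psi w_n)\|_2^2$. Every weak limit point of $\overline{\varphi_n}\,w_n$ is a thrust. Hence $\psi$ satisfies the nonlocal condition
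\begin{equation}\label{compat}
\|\mathcal P(\psi w_n)\|_2\to0\qquad\mbox{for every wave sequence.}
\end{equation}
Lemma \ref{L:rand}, with $\mathcal B(w)=-\|\mathcal P(\psi w)\|_2^2$ and $U_\lambda=S_\lambda$, then gives $\|\mathcal P\psi S_\lambda\|^2_{HS}=o(|\lambda|^{d-1})$. On the other hand, Lemma \ref{L:mean} implies
\[
\Big|\int_\R e^{-\lambda^2/k^2}\|\mathcal P\psi S_\lambda\|_{HS}^2\dd\lambda-\pi\,\|\mathcal P\psi\,e^{\Delta/2k^2}\|^2_{HS}\Big|\le c\,k^{d-1}\|\psi\|_2^2\,.
\]
For bounded $\psi$ this follows by taking traces, and by \eqref{row} it extends to $\psi\in L^2$. Consequently, as $k\to\infty$,
\[
\int_M\|\mathcal P(\psi b_y)\|_2^2\dd y=\|\mathcal P\psi\,e^{\Delta/2k^2}\|^2_{HS}=o(k^d)\,.
\]
Here we may replace $\psi$ by the constant $\psi(y)$, because \eqref{heat} gives
\[
\iint|\psi(x)-\psi(y)|^2\,b_y(x)^2\dd x\dd y\le c\,k^d\big(\psi-e^{\Delta/2k^2}\psi,\psi\big)=o(k^d)\,.
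\]
Let $E$ be a set of positive measure on which $|\psi|$ is bounded away from zero. We have shown that
\begin{equation}\label{small}
\int_E\|\mathcal Pb_y\|_2^2\dd y=o(k^d)\,.
\end{equation}

Now integrate the inequality of Lemma \ref{L:X} over $E$, and split the $H^{-1/2}$-norm at the frequency $\delta k$, with $\delta>0$ fixed. Since
\[
\int_M|(\mathcal Pb_y,e_j)|^2\dd y=\|e^{\Delta/2k^2}\mathcal Pe_j\|_2^2\le1\,,
\]
we obtain
\[
c\,|E|\,k^{d-1}\le\frac1{\delta k}\int_E\|\mathcal Pb_y\|_2^2\dd y+\sum_{\mu_j\le\delta k}\frac1{1+\mu_j}\,.
\]
By \eqref{row} and \eqref{sogge}, at most $c\,(1+n)^{d-1}$ of the $\mu_j$ lie in $[n,n+1)$. As $d\ge2$, the last sum is at most $c\,(1+\delta k)^{d-1}$. Dividing by $k^{d-1}$ and using \eqref{small}, we find $|E|\le c\,\delta^{d-1}$ for every $\delta>0$, a contradiction.\QED

\section{Controllability in Arbitrarily Short Time}
We first show that smooth states can be brought close to rest.

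\begin{theorem}\label{T:app}
Assume \eqref{GCC}. Let $u_0\in C^\infty(M)$ and $T,s,\eta>0$. Then there is $f\in C^\infty([0,T]\times M)$, supported in $[0,T]\times\omega$, such that \eqref{NLS} has a smooth solution on $[0,T]$ with $u(0)=u_0$ and $\|u(T)\|_{H^s}<\eta$.
\end{theorem}
\Proof In Definition \ref{D:def} take $m_0\ge s/2$. Cutting off in time the local smooth solution of the unforced equation, we obtain $v_*\in C^\infty([0,T]\times M)$ with $v_*(0)=u_0$, $v_*=0$ for $t\ge T/4$, and
\[
g_*:=i\partial_tv_*+\Delta v_*-N(v_*)\in C_0^\infty(J\times M)\,.
\]
Thus $\df(N+g_*)=0$. By Theorem \ref{T:dense}, $g_*$ is a limit in $C^2(\overline J;L^q)$, and hence in $\W^0_0(L^q)$, of finite sums $\sum\alpha_l\Theta_l$ as in Lemma \ref{L:thrust}. By that lemma and Lemma \ref{L:av}, $N+g_*\in\A$. Therefore $\df(N)=0$.

Consequently, there are trajectories $y_n$ of $N$ with $\partial_t^jy_n(T)\to0$ in $L^p$ for $j\le m_0$. For every $t$ and $j$,
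\[
\Delta\,\partial_t^jy_n=\partial_t^jN(y_n)-i\,\partial_t^{j+1}y_n\qquad\mbox{in }M_0\,.
\]
The right-hand side lies in $L^2$ by the choice of $p$, and $H^{2l}_{\rm loc}(M_0)$ is an algebra for $l\ge1$. Interior elliptic estimates thus show that $y_n$ is smooth on $[0,T]\times M_0$. By induction on $l$, they also give $\partial_t^jy_n(T)\to0$ in $H^{2l}_{\rm loc}(M_0)$ whenever $j+l\le m_0$.

The function $u:=(1-\chi_2)y_n+\chi_2v_*$ is smooth on $[0,T]\times M$ and equals $u_0$ at $t=0$. Its final value $(1-\chi_2)y_n(T)$ has $H^s$-norm less than $\eta$ for large $n$. Finally, $f:=i\partial_tu+\Delta u-N(u)$ is smooth and vanishes outside $\supp\chi_2$.\QED

Our main result now follows.

\begin{theorem}\label{T:main}
Let $M$ be a compact connected Riemannian manifold without boundary, of dimension $d\in\{2,3\}$, and let the open set $\omega$ satisfy \eqref{GCC}. Let $P$ be a real polynomial of degree $\sigma\ge1$, and let $s>\frac d2-\frac1{2\sigma}$. Then, for every $T>0$ and all $u_0,u_1\in H^s(M)$, there is $f\in L^\infty(0,T;H^s)$, supported in $[0,T]\times\omega$, such that \eqref{NLS} has a unique solution $u\in X_T$ with $u(0)=u_0$, and this solution satisfies $u(T)=u_1$.
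\end{theorem}
\Proof Let $T_1=\min\{1,T/6\}$. By Lemma \ref{L:local}(ii), $u_0$ can be driven to a smooth state in a time not exceeding $T_1$. By Theorem \ref{T:app}, a further time $T_1$ brings this state into the ball where Lemma \ref{L:local}(i) applies, and a third interval of length $T_1$ brings it to $0$. Setting $f=0$ afterwards, we obtain $u(T/2)=0$.

In the same way we drive $\overline{u_1}$ to $0$ on $[0,T/2]$. Equation \eqref{NLS} is invariant under $(u,f)(t)\mapsto(\overline u,\overline f)(T-t)$, so this gives a solution on $[T/2,T]$ that joins $0$ to $u_1$. Concatenating the two solutions proves existence, and uniqueness follows from \eqref{lwp}.\QED

\section{Some Comments on the Condition \eqref{GCC}}
Since the nonlinearity transmits the control to the whole manifold, one may ask whether Theorem \ref{T:main} holds for every non-empty open set $\omega$. In general it does not: the familiar obstruction for the linear equation on the sphere persists.

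\begin{proposition}
Let $M$ be the round two-dimensional sphere, let $\overline\omega$ be disjoint from the equator, and let $s>2$. There is $u_1\in H^s$ that cannot be reached from $0$, in any time $T$, by a solution $u\in C([0,T];H^s)$ of \eqref{NLS} with $f\in L^1(0,T;H^s)$ supported in $\omega$.
\end{proposition}
\Proof Let $\partial_\phi$ generate the rotations about the polar axis. The operator $Y=-\partial_\phi^2(1-\Delta)^{-1}$ is self-adjoint and of order $0$, and its principal symbol attains its maximum $1$ only over the equator. Let $B=b(Y)$, where $b$ is smooth, real and supported near $1$, with $b(1)=1$. Then $B$ is a pseudodifferential operator of order $0$ that commutes with $\Delta$ and with complex conjugation. If $\supp b$ is small enough, $B$ is smoothing on functions supported in $\overline\omega$.

By Bony's paralinearization theorem \cite{Bo},
\[
N(u)-T_{a_1}u-T_{a_2}\overline u\in L^\infty(0,T;H^{2s-1})\,,
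\]
where $T_a$ denotes the paraproduct, and $a_1=\partial_vN(u)$, $a_2=\partial_{\overline v}N(u)$ are Lipschitz in $x$. The commutators $[B,T_{a_j}]$ have order $-1$, and $2s-1>s+1$. Hence $y=Bu$ satisfies
\[
i\partial_ty+\Delta y-T_{a_1}y-T_{a_2}\overline y\in L^1(0,T;H^{s+1})\,,\qquad y(0)=0\,.
\]
Paraproducts with bounded coefficients are bounded on every Sobolev space, so $Bu(T)\in H^{s+1}$. Since the principal symbol of $B$ does not vanish identically, there is $u_1\in H^s$ with $Bu_1\notin H^{s+1}$.\QED

\begin{remark}{\rm
Both restrictions on the dimension are used in our proof. The bound $d\le3$ gives the gain in \eqref{qp}, and $d\ge2$ is needed in the last step of Theorem \ref{T:dense}. Thus we make no claim for the circle or for $d\ge4$. Nor do we cover the endpoint $s=1$ of the three-dimensional cubic equation, which is treated in large time on special manifolds in \cite{La3}. Finally, since the proof proceeds by contradiction, it gives no estimate of the size of $f$ as $T\to0$.}
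\end{remark}

\end{document}
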